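\documentclass[letterpaper,12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\q}{\mathbf q}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\fS}{\mathfrak S}
\DeclareMathOperator{\Leb}{m}
\DeclareMathOperator{\ord}{ord}

\title{The inhomogeneous Duffin--Schaeffer conjecture\\ with optimal extra divergence}
\author{Claude}
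\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The inhomogeneous Duffin--Schaeffer conjecture predicted that if $\sum\varphi(q)\psi(q)/q$ diverges, then for almost every $x$ the inequality $|qx-a-\gamma|<\psi(q)$ has infinitely many coprime solutions $a,q$. It was recently disproved. We determine how far it is from being true. For every real $\gamma$, the conjecture holds once the terms of the series are divided by $\log\log q/\log\log\log q$. No function of smaller order will do, already for $\gamma=1$. If $\gamma$ is irrational and not Liouville, it is enough to divide by $(\log\log q)^\eps$, and we also obtain an asymptotic formula for the number of solutions. The main tool is an estimate of Koukoulopoulos--Maynard type for pairs of denominators whose ratio lies in an arbitrary sparse set.
\end{abstract}

\tableofcontents

\section*{Notation and conventions}

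\begin{itemize}
\item $\RR_+=[0,\infty)$, $\TT=\RR/\ZZ$, and $\Leb$ is Lebesgue measure. The letter $p$ denotes a prime, and $\varphi,\tau,\omega$ are the usual arithmetic functions.
\item For a pair $(q,r)\in\NN^2$ we always write $g=\gcd(q,r)$, $u=q/g$ and $v=r/g$. We call $(u,v)$ the \emph{ratio} of the pair.
\item A \emph{dyadic} number is an integer power of $2$, and $a\sim A$ means $A\leq a<2A$.
\item For a nonnegative sequence $x$, we write $\|x\|=\sum_q x_q$.
\item An iterated logarithm that is undefined or smaller than $1$ is read as $1$.
\end{itemize}

\section{Introduction and results}

\subsection{Setting}

Given a shift $\gamma\in\RR$ and a function $\psi:\NN\to\RR_+$, put
\[
A_q=\{x\in\TT: |qx-a-\gamma|<\psi(q)\text{ for some $a\in\ZZ$ with }\gcd(a,q)=1\},
\]
and let $W'(\psi,\gamma)=\limsup_{q\to\infty}A_q$. Since $\Leb(A_q)\leq2\varphi(q)\psi(q)/q$, this set is null whenever $\sum\varphi(q)\psi(q)/q$ converges. Our subject is the amount of divergence that forces it to have full measure.

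\begin{definition}
A function $\Delta:\NN\to[1,\infty)$ is \emph{sufficient for $\gamma$} if, for every $\psi:\NN\to\RR_+$,
\begin{equation}\label{eq:sufficient}
\sum_{q=1}^\infty\frac{\varphi(q)\psi(q)}{q\,\Delta(q)}=\infty\qquad\implies\qquad\Leb(W'(\psi,\gamma))=1.
\end{equation}
\end{definition}

\subsection{Dichotomies and counterexamples}

Duffin and Schaeffer (1941, \cite{DS}) conjectured that $\Delta=1$ is sufficient for $\gamma=0$. Haynes, Pollington and Velani (2012, \cite{HPV}) began a systematic study of the conjecture under ``extra divergence,'' that is, with a growing $\Delta$. This line of work reached $\Delta(q)=(\log q)^\eps$ in \cite{ALMTZ}. Koukoulopoulos and Maynard (2020, \cite{KM}) then proved the conjecture itself, and Aistleitner, Borda and Hauke (2023, \cite{ABH}) added an asymptotic count of the solutions.

The \emph{inhomogeneous Duffin--Schaeffer conjecture} asserts that $\Delta=1$ is sufficient for every $\gamma$. It was put forward by Ram\'irez (2017, \cite{R17}). In \cite[\S2.6]{Rboot} he showed that it would imply its analogue for linear forms. He also pointed out that coprimality does not prevent the centers $(a+\gamma)/q$ from nearly coinciding, so that the conjecture might need correcting.

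It does. In 2026, Hauke-Treuer, Maynard and Pollington \cite{HMP}, and independently He and Liao \cite{HL}, disproved it for all nonzero rational shifts and for certain Liouville shifts. These papers leave open what can replace it. In particular, \cite{HMP} singles out non-Liouville shifts as a case that remains widely open.

More is known when the condition $\gcd(a,q)=1$ is dropped or altered. With unrestricted numerators, Sz\"usz (1958, \cite{Szusz}) and Schmidt (1964, \cite{Schmidt}) treated monotonic $\psi$, and Yu \cite{Yu19,Yu21} treated nonmonotonic $\psi$ under additional divergence or decay hypotheses. Beresnevich, Hauke and Velani \cite{BHV} proved a full dichotomy for rational $\gamma=\ell/k$ under the different condition $\gcd(ka+\ell,q)=1$. A recent preprint of OpenAI \cite{OAI} proves the \emph{weak} conjecture: for every $\gamma$, divergence of $\sum\varphi(q)\psi(q)/q$ gives full measure when all numerators are allowed. By the counterexamples above, that statement cannot be upgraded to coprime numerators.

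\subsection{Main results}

The first theorem repairs the conjecture. It places no condition on $\gamma$ and no condition on $\psi$ other than divergence.

\begin{theorem}\label{thm:main}
For every $\gamma\in\RR$ and every $\psi:\NN\to\RR_+$,
\[
\sum_{q=1}^\infty\frac{\varphi(q)\psi(q)}{q}\cdot\frac{\log\log\log q}{\log\log q}=\infty\qquad\implies\qquad\Leb(W'(\psi,\gamma))=1.
\]
\end{theorem}

The second shows that the extra factor has exactly the right order.

\begin{theorem}\label{thm:sharp}
Let $\gamma\neq0$, and suppose that $|\gamma-\ell/k|<e^{-k^2}$ for infinitely many pairs $(\ell,k)\in\ZZ\times\NN$. Then no function
\[
\Delta(q)=o\left(\frac{\log\log q}{\log\log\log q}\right)
\]
is sufficient for $\gamma$.
\end{theorem}

\begin{remark*}
The fractions $\ell/k$ need not be reduced. So Theorem~\ref{thm:sharp} covers every nonzero rational and a residual set of irrationals. The counterexamples in \cite{HMP} are for $\Delta=1$, with $e^{-k^{12}}$ in place of $e^{-k^2}$.
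\end{remark*}

For shifts that stay away from the rationals, much less is needed, and the solutions can be counted.

\begin{theorem}\label{thm:dioph}
Let $\gamma$ be irrational and not Liouville, and let $\eps>0$.
\begin{enumerate}
\item[a)] The function $\Delta(q)=(\log\log q)^\eps$ is sufficient for $\gamma$.
\item[b)] Let $\psi:\NN\to[0,1/2]$ and $\Psi(Q)=\sum_{q\leq Q}2\varphi(q)\psi(q)/q$. If $\Psi(Q)\geq(\log\log Q)^\eps$ for all large $Q$, then for almost every $x$,
\[
\#\{q\leq Q:x\in A_q\}=(1+o(1))\Psi(Q)\qquad(Q\to\infty).
\]
\end{enumerate}
\end{theorem}

\begin{remark*}
We do not determine the best $\Delta$ for an individual non-Liouville shift.
\end{remark*}

Theorems~\ref{thm:main} and~\ref{thm:dioph} rest on the following estimate, in which the shift plays no part. Say that $\cB\subseteq\NN^2$ has \emph{density at most $\beta$} if, for all dyadic $U,V\geq1$, it contains at most $\beta UV$ points $(u,v)$ with $u\sim U$ and $v\sim V$.

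\begin{theorem}\label{thm:sparse}
For every $\sigma\in[2/5,1/2)$ there is a $C>0$ such that the following holds. Let $L\geq2$, let $x,y:\NN\to\RR_+$ be supported in $[1,\exp\exp L]$, and let $\cB\subseteq\NN^2$ have density at most $\beta\in(0,1]$. Then
\[
\sum_{\substack{q,r:\ (u,v)\in\cB\\ 1\leq vx_q<4,\ \ 1\leq uy_r<4}}x_qy_r\ \ll_\sigma\ \beta^{1/10}L^{C}\,(\|x\|\,\|y\|)^{1-\sigma}.
\]
\end{theorem}

The estimates of \cite{KM,HVW} gain from one particular sparse set of ratios, namely those with many prime factors. Here $\cB$ is arbitrary. It is essential for us that the exponent of $\beta$ does not deteriorate as $\sigma\to1/2$.

\subsection{About the proofs}

\paragraph{The extra factor.}
Suppose that $\gamma$ is very close to $\ell/k$. The centers are then essentially the fractions $(ka+\ell)/(kq)$, and one that can be reduced may be shared by very many denominators. The remedy is to restrict $\gcd(ka+\ell,q)$, an idea that appears in \cite{Schmidt,CT,BHV}. We impose such a restriction on top of $\gcd(a,q)=1$. It turns out that common factors as large as a small power of $\log\log q$ can be tolerated. The second restriction therefore sieves only by the larger primes, and it keeps a proportion $\gg\log\log\log q/\log\log q$ of the numerators. The example in \S\ref{sec:examples} shows that the discarded numerators can indeed be useless.

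\paragraph{Overlaps.}
The overlap of $A_q$ and $A_r$ is a sum of sieve weights over a window of integers centered at $\gamma(u-v)$. It can be too large in two ways. A very short window may happen to contain an integer, or the window may contain an integer whose weight is abnormally high. Once certain dyadic parameters are fixed, each of these events confines $(u,v)$ to a sparse set, and Theorem~\ref{thm:sparse} makes it negligible.

\paragraph{Sparse ratios.}
At large primes, the proof of Theorem~\ref{thm:sparse} follows the concentration argument of Green--Walker \cite{GW} and Hauke-Treuer--Vazquez--Walker \cite{HVW}, which descends from \cite{KM}. At small primes it uses a trilinear inequality (Lemma~\ref{lem:young}) that is proved one prime at a time. A bilinear inequality of a similar kind appears in \cite{OAI}, as does the idea of combining concentration with the equidistribution of multiples of $\gamma$. No result of that paper is used here.

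\section{An application: one dimension $\implies$ linear forms}

The bootstraps of Ram\'irez \cite{Rboot} carry our results over to dual approximation. This gives the corrected form of the $n$-by-$1$ case of \cite[Conjecture~2.4]{Rboot}.

\begin{theorem}\label{thm:forms}
Let $n\geq1$, $\gamma\in\RR$ and $\Delta(d)=\log\log d/\log\log\log d$. Suppose that $\psi:\ZZ^n\to\RR_+$ satisfies
\[
\sum_{\q\neq\mathbf 0}\frac{\varphi(d)\psi(\q)}{d\,\Delta(d)}=\infty\qquad(d=\gcd(\q)).
\]
Then for almost every $\mathbf x\in\TT^n$ there are infinitely many $\q$ such that $|\q\cdot\mathbf x-a-\gamma|<\psi(\q)$ for some $a$ with $\gcd(a,\q)=1$. If $\gamma$ is irrational and not Liouville, the same holds with $\Delta(d)=(\log\log d)^\eps$.
\end{theorem}

\begin{proof}
We follow \cite[Theorem~2.5]{Rboot}. After reflecting coordinates and discarding terms, we may assume that $\psi$ is supported on nonzero vectors with nonnegative entries. Suppose the series diverges along the multiples of one primitive vector $\q'$. Then we apply Theorem~\ref{thm:main} or~\ref{thm:dioph}(a) to $d\mapsto\psi(d\q')$ and pull back by the measure-preserving map $\mathbf x\mapsto\q'\cdot\mathbf x$.

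Otherwise, let $\Psi_Q(d)$ be the sum of $\psi(d\q')$ over primitive $\q'$ of maximum norm at least $Q$. Then $\sum_d\varphi(d)\Psi_Q(d)/(d\Delta(d))$ diverges for every $Q$. So either some $\Psi_Q(d)$ is infinite, or $\Leb(W'(\Psi_Q,\gamma))=1$ for every $Q$. By \cite[Proposition~2.1 and Theorem~1.2(a)]{Rboot}, each alternative gives full measure in $\TT^n$. The spacing hypothesis needed there holds for shifted reduced residues, as noted in \cite[\S2.6]{Rboot}.
\end{proof}

Taking $\psi$ supported on a coordinate axis shows that Theorem~\ref{thm:forms} is sharp for every $n$ and every $\gamma$ covered by Theorem~\ref{thm:sharp}.

\section{Examples: proof of Theorem~\ref{thm:sharp}}\label{sec:examples}

As in \cite{DS,HMP,HL}, the denominators are divisors of one large squarefree number. The new feature is that they all omit the same, very large, number of its prime factors.

Let $(\ell,k)$ be as in the theorem, with $k$ large. Put
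\[
y=\exp(k^{1/4}),\qquad K=\lceil k^{3/2}\rceil,\qquad N=\prod_{p\leq y}p .
\]
Then $k\leq K$ and $0<|\ell|\leq K$. Let $\cS_j$ be the set of numbers $N/b$, where $b$ is a product of $j$ distinct primes from $(K,y]$, and let $X_j=\sum_{q\in\cS_j}q$. Since $\sum_{p\leq y}1/p\leq\log k$, we have
\begin{equation}\label{eq:XK}
X_K\leq N\frac{(\log k)^K}{K!}\leq N,\qquad kX_{K+1}\leq\frac{k\log k}{K+1}X_K\leq\frac{\log k}{(\log y)^2}X_K .
\end{equation}
Every $q\in\cS_K$ lies in $[Ny^{-K},N]$. Hence $\log\log q\asymp\log y$ and $\varphi(q)/q\gg1/\log y$.

Let $\psi_k(q)=\rho q$ on $\cS_K$ and $\psi_k=0$ elsewhere, with $\rho>0$ chosen so that
\[
\sum_q\frac{\varphi(q)\psi_k(q)}{q\,\Delta(q)}=1.
\]
Then $\rho X_K\geq1$, and the hypothesis on $\Delta$ gives
\begin{equation}\label{eq:rhoX}
\rho X_K=o\left(\frac{(\log y)^2}{\log k}\right)\qquad(k\to\infty).
\end{equation}
For $q\in\cS_K$ we have $\psi_k(q)\geq q/N\geq y^{-K}>|\gamma-\ell/k|$. So each point of $A_q$ is within $2\rho$ of a fraction $(ka+\ell)/(kq)$ with $\gcd(a,q)=1$. We count these fractions modulo $1$.

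If $ka+\ell$ and $q$ share a prime $p>K$, the fraction can be written with denominator $k(q/p)$, and $q/p\in\cS_{K+1}$. There are at most $kX_{K+1}$ such fractions in total. Otherwise $a$ avoids two distinct classes modulo each prime $p>K$ dividing $q$. The number of such $a$ modulo $q$ is
\[
q\prod_{p\leq K}\left(1-\frac1p\right)\prod_{p\mid q,\ p>K}\left(1-\frac2p\right)\ll q\,\frac{\log k}{(\log y)^2}.
\]
Here we used Mertens' theorem and the fact that the $K$ omitted primes have reciprocal sum at most $1$. By \eqref{eq:XK} and \eqref{eq:rhoX},
\[
\Leb\Big(\bigcup_{q\in\cS_K}A_q\Big)\ll\rho X_K\frac{\log k}{(\log y)^2}=o(1).
\]
Choose a sequence of values of $k$ along which these measures are summable and the supports of the $\psi_k$ are disjoint. Let $\psi$ be the sum of those $\psi_k$. The series in \eqref{eq:sufficient} diverges, while $W'(\psi,\gamma)$ is null by the Borel--Cantelli lemma. \qed

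\section{Arithmetic and geometric tools}

From now on, $\sigma$ denotes a number in $[2/5,1/2)$ and $\theta=1-\sigma$. The one deep result that we import is the following form of the Koukoulopoulos--Maynard estimate. It is the case $f=g=\varphi$, $C=0$ of the cited theorem.

\begin{theorem}[Hauke-Treuer--Vazquez--Walker, {\cite[Theorem~1.7]{HVW}}]\label{thm:HVW}
If $x,y:\NN\to\RR_+$ are finitely supported, then
\[
\sum_{\substack{q,r\\ vx_q\leq\varphi(q)/q,\ \ uy_r\leq\varphi(r)/r}}x_qy_r\ \ll_\sigma\ (\|x\|\,\|y\|)^\theta .
\]
\end{theorem}

The next two lemmas are used in the proof of Theorem~\ref{thm:sparse}. The first is a variant of \cite[Lemma~2.1]{GW}.

\begin{lemma}\label{lem:vectors}
Let $(\xi_i)$ and $(\zeta_j)$ be finitely supported probability vectors on $\ZZ$. Let $k$ maximize $\xi_k\zeta_k$, write $\xi_k\zeta_k=1-\eta$, and put $S_d=\sum_{i-j=d}(\xi_i\zeta_j)^\theta$. Then
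\[
S_0\leq1-(\theta-\tfrac12)\eta,\qquad S_d\leq3\eta^\theta\quad(d\neq0).
\]
Moreover, a term in which exactly one of $i,j$ equals $k$ is at most $\eta^\theta$. For each $d$, the terms of $S_d$ with $i,j\neq k$ add up to at most $\eta^{2\theta}$.
\end{lemma}

\begin{proof}
By Cauchy--Schwarz, $S_0\leq(1-\eta)^{\theta-1/2}\sum_i(\xi_i\zeta_i)^{1/2}\leq(1-\eta)^{\theta-1/2}$, which gives the first bound. Each vector has mass at most $\eta$ away from $k$. This bounds the terms with exactly one index equal to $k$. The terms with $i,j\neq k$ add up to at most $\big(\sum(\xi_i\zeta_j)^{1/2}\big)^{2\theta}\leq\eta^{2\theta}$. The bound on $S_d$ follows.
\end{proof}

\begin{lemma}\label{lem:young}
There is a $C_0=C_0(\sigma)$ such that, for all finitely supported $x,y:\NN\to\RR_+$ and all nonnegative functions $h$ on the positive rationals,
\[
\sum_{q,r}(x_qy_r)^\theta h(q/r)^\sigma\leq(\|x\|\,\|y\|)^\theta\Big(\sum_{\gcd(u,v)=1}h(u/v)\,\tau(uv)^{C_0}\Big)^\sigma .
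\]
\end{lemma}

\begin{proof}
Choose $C_0$ so that $9\sum_{d\neq0}(1+|d|)^{-C_0\sigma/\theta}\leq\theta-\frac12$. We induct on the number of primes that divide some member of the supports. The case of no primes is trivial.

Let $p$ be one of these primes, and normalize $\|x\|=\|y\|=1$. Let $\xi_i$ be the $x$-mass of $\{\ord_pq=i\}$, and let $\zeta_j$ be the $y$-mass of $\{\ord_pr=j\}$. Put
\[
H_d=\sum_{\gcd(u,v)=1,\ p\nmid uv}h(p^du/v)\,\tau(uv)^{C_0}.
\]
By induction, the pairs with valuations $(i,j)$ contribute at most $(\xi_i\zeta_j)^\theta H_{i-j}^\sigma$. By H\"older's inequality the total is at most
\[
\sum_dS_dH_d^\sigma\leq\Big(\sum_dS_d^{1/\theta}(1+|d|)^{-C_0\sigma/\theta}\Big)^\theta\Big(\sum_d(1+|d|)^{C_0}H_d\Big)^\sigma .
\]
Lemma~\ref{lem:vectors} gives $S_0^{1/\theta}\leq1-(\theta-\frac12)\eta$ and $S_d^{1/\theta}\leq9\eta$ for $d\neq0$. So the first factor is at most $1$, and the second is the required bound.
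\end{proof}

In the next two lemmas, $T$ is large and $Z=(\log T)^6$. The first is a form of Brun's pure sieve.

\begin{lemma}\label{lem:sieve}
For each $p\leq Z$, let $\fS_p:\ZZ\to[0,1+6/p]$ have period $p$ and mean $1$. Then, uniformly in these functions and in the interval $I$,
\[
\sum_{n\in I}\prod_{p\leq Z}\fS_p(n)\leq(1+O(1/Z))\,|I|+T^{o(1)}.
\]
\end{lemma}

\begin{proof}
The function $h_p=\fS_p-1$ has mean zero and satisfies $|h_p|\leq3$, and the mean of $|h_p|$ is at most $12/p$. For $d$ dividing $\prod_{p\leq Z}p$, write $h_d=\prod_{p\mid d}h_p$. Let $J=\lceil(\log T)^{1/2}\rceil$. Expand the product, and group the terms with $\omega(d)\geq J$ according to their $J$ smallest primes. This gives
\[
\prod_{p\leq Z}\fS_p\leq\sum_{\omega(d)<J}h_d+\prod_{p\leq Z}\Big(1+\frac6p\Big)\sum_{\omega(d)=J}|h_d|.
\]
The right-hand side has mean $1+O\big((\log Z)^6(13\log\log Z)^J/J!\big)=1+O(1/Z)$. It has at most $Z^J$ terms, each of period at most $Z^J$ and of size $O(3^J(\log Z)^6)$. Replacing each term by its mean therefore changes the sum over $I$ by at most $Z^{O(J)}=T^{o(1)}$.
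\end{proof}

Let $\cP$ be a set of primes in $(Z,e^{2T}]$. Call an integer $m$ \emph{rich in $\cP$} if
\[
\sum_{p\in\cP,\ p\mid m}\frac1p\geq(\log T)^{-2}.
\]
When $\cP$ consists of all the primes in $(Z,e^{2T}]$, we simply say \emph{rich}.

\begin{lemma}\label{lem:rich}
Consider a finite list of integers. Suppose that at most $X/d+Y$ of its entries are divisible by $d$, whenever $d$ is a product of distinct primes from $\cP$. Then for every integer $1\leq J\leq\frac12(\log T)^4$, the number of entries that are rich in $\cP$ is at most
\[
X\big(2(\log T)^{-4}\big)^J+Y\big(4(\log T)^3\big)^J .
\]
In particular, for every $X\geq1$,
\begin{equation}\label{eq:rich}
\#\{m:0<|m|\leq X,\ m\text{ rich}\}\leq2X\exp(-(\log T)^4).
\end{equation}
\end{lemma}

\begin{proof}
Let $d$ run over the products of $J$ distinct primes from $\cP$. If $m$ is rich in $\cP$, then choosing these primes one at a time gives
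\[
J!\sum_{d\mid m}\frac1d\geq\big((\log T)^{-2}-J/Z\big)^J\geq\big(2(\log T)^2\big)^{-J}.
\]
Summed over the list, the left-hand side is at most $X(\sum_{\cP}p^{-2})^J+Y(\sum_{\cP}p^{-1})^J$. This is at most $XZ^{-J}+Y(2\log T)^J$, which proves the first claim. For \eqref{eq:rich}, take $Y=0$ and $J$ as large as allowed.
\end{proof}

The last tool counts lattice points near a line of slope $\gamma$.

\begin{lemma}\label{lem:lattice}
Let $U,K\geq1$ and $D,\eta>0$. Suppose there are no coprime integers $k_0,\ell_0$ with $1\leq k_0\leq K$ and $|k_0\gamma-\ell_0|\leq\eta/U$. Then for each $v$, the region
\[
\{(u,n):u\sim U,\ |n+\gamma(v-u)|<D\}
\]
contains $\ll UD/d+1+D+U/K+UD/\eta$ points of any coset of a sublattice of $\ZZ^2$ of index $d$.
\end{lemma}

\begin{proof}
The region is convex and has area $2UD$. If the points are not collinear, Pick's theorem bounds their number by $4UD/d+2$. A vertical line contains at most $1+2D$ of them. A line with primitive direction $(k_0,\ell_0)$, where $k_0\geq1$, contains at most
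\[
1+\min\left(\frac U{k_0},\frac{2D}{|k_0\gamma-\ell_0|}\right)\leq1+\frac UK+\frac{2UD}\eta . \qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:sparse}}

Implied constants in this section depend only on $\sigma$. Put $Q=\exp\exp L$. Call the pairs $(q,r)$ in the sum \emph{edges}, and call $x_qy_r$ the \emph{weight} of an edge. Every edge satisfies
\begin{equation}\label{eq:edge}
x_qy_r\leq\frac{16}{uv}.
\end{equation}
Write $e(\cV,\cW)$ for the total weight of the edges in $\cV\times\cW$, and $x(\cV)=\sum_{q\in\cV}x_q$. Choose nonempty subsets $\cV,\cW$ of the supports of $x,y$ that maximize
\[
\Gamma=\frac{e(\cV,\cW)}{(x(\cV)\,y(\cW))^\theta}.
\]
It suffices to prove that $\Gamma\ll\beta^{1/10}L^C$, so we may assume that $\Gamma\geq\beta$. From now on we consider only edges in $\cV\times\cW$.

\paragraph{Large primes.}
Fix $\sigma'<\sigma$ so close to $\sigma$ that
\begin{equation}\label{eq:sigmaprime}
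2\theta\sigma'/\sigma>1\qquad\text{and}\qquad\theta\sigma'/\sigma+2\sigma'>1 .
\end{equation}
Let $Z_0=(\beta^{-1}\log Q)^{C_1}$, where $C_1=C_1(\sigma)\geq2$ is large, and let $p>Z_0$. Split $\cV$ and $\cW$ into sets $\cV_i$ and $\cW_j$ according to $\ord_p$. Put
\[
\xi_i=\frac{x(\cV_i)}{x(\cV)},\qquad\zeta_j=\frac{y(\cW_j)}{y(\cW)},\qquad m_{ij}=\frac{e(\cV_i,\cW_j)}{e(\cV,\cW)}.
\]
We claim that
\begin{equation}\label{eq:mij}
m_{ij}\leq(\xi_i\zeta_j)^\theta p^{-\sigma'|i-j|}.
\end{equation}
For $i=j$ this follows from the maximality of $\Gamma$. Suppose that $d=|i-j|\geq1$. By \eqref{eq:edge}, an edge has weight at most $(x_qy_r)^\theta(16/uv)^\sigma$. The edges in $\cV_i\times\cW_j$ have $p^d\mid uv$, so Lemma~\ref{lem:young} gives
\[
\frac{e(\cV_i,\cW_j)}{(x(\cV_i)y(\cW_j))^\theta}\leq\Big(16\sum_{n\leq Q^2,\ p^d\mid n}\frac{\tau(n)^{C_0+1}}n\Big)^\sigma\leq p^{-\sigma d}(2^d\log Q)^{O(1)}
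\]
whenever $\cV_i$ and $\cW_j$ are nonempty. Dividing by $\Gamma\geq\beta$ gives \eqref{eq:mij}, provided that $C_1$ is large enough.

Let $k=k_p$ and $\eta$ be as in Lemma~\ref{lem:vectors}. Summing \eqref{eq:mij} over $i$ and $j$, we obtain
\[
1\leq1-(\theta-\tfrac12)\eta+O(p^{-\sigma'}\eta^\theta),
\]
and hence $\eta\ll p^{-\sigma'/\sigma}$. The same lemma and \eqref{eq:sigmaprime} now give
\[
\sum_{|i-k_p|+|j-k_p|\geq2}m_{ij}\ll\eta^{2\theta}+p^{-2\sigma'}\eta^\theta\ll p^{-1-c}
\]
for some $c=c(\sigma)>0$. Call an edge \emph{simple} if $|\ord_pq-k_p|+|\ord_pr-k_p|\leq1$ for every $p>Z_0$. Summing over $p$, we see that the simple edges carry at least half of the weight, provided that $C_1$ is large enough.

Let $N=\prod_{p>Z_0}p^{k_p}$. The product is finite, since $k_p=0$ for $p>Q$. Write
\[
q=q_0N\frac{a_1}{b_1},\qquad r=r_0N\frac{a_2}{b_2},
\]
where $q_0,r_0$ are the parts of $q,r$ composed of primes $p\leq Z_0$, and both fractions are in lowest terms. Then $b_1$ and $b_2$ divide $N$. For a simple edge, the numbers $a_1,b_1,a_2,b_2$ are pairwise coprime. If $(u_0,v_0)$ denotes the ratio of $(q_0,r_0)$, it follows that
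\begin{equation}\label{eq:uv}
u=u_0a_1b_2,\qquad v=v_0a_2b_1 .
\end{equation}
A simple edge also has $N\mid qr$. Thus $N$ has at most $2\log Q$ prime factors. All of them exceed $(\log Q)^2$, so
\begin{equation}\label{eq:bsum}
\sum_{b\mid N}b^{-1/2}\ll1 .
\end{equation}

\paragraph{Small primes.}
Divide the simple edges into classes according to the dyadic numbers $U_0,V_0,A_1,A_2$ with $u_0\sim U_0$, $v_0\sim V_0$, $a_1\sim A_1$ and $a_2\sim A_2$. Fix a class, and let $\cV'$ and $\cW'$ be the sets of those $q$ and $r$ that occur in it.

For coprime $u_0\sim U_0$ and $v_0\sim V_0$ composed of primes $p\leq Z_0$, define
\[
h(u_0/v_0)=\sum_{b_1,b_2\mid N}\ \sum_{a_1\sim A_1,\ a_2\sim A_2}\frac{16\cdot\mathbf 1_{\cB}(u,v)}{uv}.
\]
Here $a_1,a_2$ have no prime factor $p\leq Z_0$, and $u,v$ are given by \eqref{eq:uv}. Put $h=0$ elsewhere.

Let $X_{q_0}$ be the $x$-mass of the members of $\cV'$ with a given $q_0$, and define $Y_{r_0}$ likewise. The edges of the class with given $(q_0,r_0)$ have total weight at most $X_{q_0}Y_{r_0}$. By \eqref{eq:edge}, this weight is also at most $h(q_0/r_0)$. It is therefore at most $(X_{q_0}Y_{r_0})^\theta h(q_0/r_0)^\sigma$. By Lemma~\ref{lem:young}, the whole class has weight at most
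\begin{equation}\label{eq:class}
(x(\cV')y(\cW'))^\theta\,\Sigma^\sigma,\qquad\text{where}\quad\Sigma=\sum_{\gcd(u_0,v_0)=1}h(u_0/v_0)\,\tau(u_0v_0)^{C_0}.
\end{equation}

To bound $\Sigma$, fix $b_1$ and $b_2$. The map $(u_0,a_1,v_0,a_2)\mapsto(u,v)$ is then injective, and its image meets $O(1)$ dyadic boxes. So the sum of $\mathbf 1_{\cB}(u,v)/(uv)$ over these four variables is $O(\beta)$. Let $G(U_0)$ be the sum of $\tau(u_0)^{2C_0}/u_0$ over the $u_0\sim U_0$ composed of primes $p\leq Z_0$. Cauchy--Schwarz and \eqref{eq:bsum} give
\[
\Sigma\ll\sum_{b_1,b_2\mid N}\beta^{1/2}\left(\frac{G(U_0)G(V_0)}{b_1b_2}\right)^{1/2}\ll\big(\beta\,G(U_0)G(V_0)\big)^{1/2}.
\]
By Rankin's trick,
\[
G(U_0)\leq U_0^{-1/\log Z_0}\prod_{p\leq Z_0}(1+O(1/p))\ll U_0^{-1/\log Z_0}(\log Z_0)^{O(1)}.
\]

It remains to sum \eqref{eq:class} over the classes. Fix $U_0$ and $V_0$. The number $q$ determines $a_1$ and $b_1$. The condition $1\leq v_0a_2b_1x_q<4$ then leaves $O(1)$ possibilities for $A_2$. So each $q$ lies in $\cV'$ for only $O(1)$ choices of $(A_1,A_2)$, and the same is true of each $r$ and $\cW'$. Since $\theta\geq1/2$, Cauchy--Schwarz gives
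\[
\sum_{A_1,A_2}(x(\cV')y(\cW'))^\theta\ll(x(\cV)y(\cW))^\theta .
\]
Finally we sum over the dyadic $U_0$ and $V_0$, and find
\[
\Gamma\ll\beta^{\sigma/2}(\log Z_0)^{O(1)}\ll\beta^{1/5}\big(L+\log(1/\beta)\big)^{O(1)}\ll\beta^{1/10}L^{O(1)}.
\]
This proves the theorem. \qed

\section{Properties of approximation sets}\label{sec:sets}

Fix $\gamma\neq0$ and $\eps\in(0,1/2]$. Implied constants may now depend on both. Let $L$ be sufficiently large, and put $z=L^{\eps/10}$. All denominators under consideration satisfy $q\leq\exp\exp L$ and $\psi(q)>0$. Let $\psi^*(q)$ be the largest dyadic number not exceeding $\psi(q)$.

Fix $\kappa\in(0,1/10]$ and a sufficiently small $\psi_0>0$, both depending only on $\gamma$.

\begin{definition}
We call $q$ \emph{resonant} if $\psi^*(q)\leq\psi_0$ and there is a reduced fraction $\ell_q/k_q$ with
\[
1\leq k_q\leq\psi^*(q)^{-\kappa},\qquad|\gamma-\ell_q/k_q|\leq\psi^*(q)^{1/2}.
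\]
If $q$ is not resonant, we put $(k_q,\ell_q)=(1,0)$.
\end{definition}

Since $\psi_0$ is small, such a fraction is unique, and it is a convergent of $\gamma$ by Legendre's criterion. Note that $(k_q,\ell_q)$ depends only on $\psi^*(q)$. If $\gamma$ is irrational and not Liouville, we choose $\kappa$ and $\psi_0$ so small that no $q$ is resonant.

For $p\mid q$, let $\Omega_p(q)\subseteq\ZZ/p\ZZ$ consist of the class $0$ and, if $p>z$ and $p\nmid k_q$, the class $-\ell_q/k_q$. For $p\nmid q$, let $\Omega_p(q)$ be empty. Let $R_0(q)$ be the set of integers that avoid every $\Omega_p(q)$, and let
\[
\delta(q)=\prod_p\left(1-\frac{\#\Omega_p(q)}p\right)
\]
be its density. The numerators that we keep are those in
\[
R(q)=\{a\in R_0(q):\gcd(k_qa+\ell_q,q)\leq z^4\}.
\]
They are all coprime to $q$. If $q$ is not resonant, then $R(q)=R_0(q)$ consists of all the integers coprime to $q$.

\begin{lemma}\label{lem:numerators}
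The set $R(q)$ has density $\delta_1(q)\geq\delta(q)/2$. An interval $I$ contains $\delta_1(q)|I|+O(z^{5z}3^{\omega(q)})$ of its elements.
\end{lemma}

\begin{proof}
For $a\in R_0(q)$, the number $\gcd(k_qa+\ell_q,q)$ is composed of primes $p\leq z$. It is divisible by $p^i$ for a proportion at most $1/\varphi(p^i)$ of these $a$. So the mean of its logarithm is at most
\[
\sum_{p\leq z}\sum_{i\geq1}\frac{\log p}{\varphi(p^i)}=\log z+O(1)\leq2\log z .
\]
The first claim follows from Markov's inequality. The conditions at the primes $p\leq z$, including the bound on the greatest common divisor, are periodic modulo $\prod_{p\leq z}p^{i_p}$, where $z^4<p^{i_p}\leq z^5$. Inclusion--exclusion over the remaining primes gives the second claim.
\end{proof}

Given weights $w(q)>0$, put $\mu(q)=w(q)\psi(q)$ and
\[
f_q(x)=\frac{w(q)}{\delta(q)}\,\#\{a\in R(q):|qx-a-\gamma|<\psi(q)\}.
\]
This function on $\TT$ vanishes outside $A_q$, and $\mu(q)\leq\int f_q\leq2\mu(q)$.

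Let $(q,r)$ be a pair, and let $U,V$ be the dyadic numbers with $u\sim U$ and $v\sim V$. Define
\[
s=V\psi^*(q),\qquad t=U\psi^*(r),\qquad D=4(s+t).
\]
We call $(s,t)$ the \emph{type} of the pair. Thus $s\leq v\psi(q)<4s$ and $t\leq u\psi(r)<4t$. The \emph{window} of the pair is the set of integers $n$ with
\[
|n+\gamma(v-u)|<D .
\]
An integer $n$ in the window is \emph{active} if $n=av-bu$ for some $a\in R(q)$ and $b\in R(r)$. Finally, put
\[
c_p(n)=\#\{(\alpha,\alpha')\in\Omega_p(q)\times\Omega_p(r):\alpha v-\alpha'u\equiv n\bmod p\}.
\]
The following is a shifted version of the overlap computation of Pollington and Vaughan \cite{PV}. It remains valid if different values of $L$ are used for $q$ and for $r$.

\begin{lemma}\label{lem:overlap}
We have
\begin{equation}\label{eq:overlap}
\int f_qf_r\leq\mu(q)\mu(r)\sum_{n\text{ active}}\Lambda(n)\fS(n),\qquad\fS(n)=\prod_{p\mid qr}\fS_p(n),
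\end{equation}
where $0\leq\Lambda\leq16/D$ and the following hold.
\begin{enumerate}
\item[a)] Each $\fS_p$ has period $p$ and mean $1$, and takes values in $[0,1+6/p]$.
\item[b)] Let $p\nmid uv$. If $c_p(n)=0$ then $\fS_p(n)\leq1$. If $c_p(n)=1$ then $\fS_p(n)\leq p/(p-1)$.
\item[c)] For every large $T$, with $Z=(\log T)^6$,
\[
\sum_{n\in\ZZ}\Lambda(n)\prod_{p\mid qr,\ p\leq Z}\fS_p(n)\leq4+O(1/Z)+T^{o(1)}/D .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $t_1=v\psi(q)$ and $t_2=u\psi(r)$. Define
\[
\Lambda(n)=\frac1{t_1t_2}\big(\mathbf 1_{(-t_1,t_1)}*\mathbf 1_{(-t_2,t_2)}\big)\big(n+\gamma(v-u)\big).
\]
As a function of a real variable, $\Lambda$ is unimodal and has integral $4$. Its maximum is $2/\max(t_1,t_2)\leq16/D$, and it vanishes at the integers outside the window. The intervals centered at $(a+\gamma)/q$ and $(b+\gamma)/r$ meet in a set of length
\[
\frac{t_1t_2}{guv}\Lambda(av-bu)=\frac{\psi(q)\psi(r)}g\Lambda(av-bu).
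\]

We must sum over $(a,b)\in R(q)\times R(r)$ modulo translation by $(q,r)$. The solutions of $av-bu=n$ are then $(a_0+uj,b_0+vj)$, with $j$ taken modulo $g$. For active $n$, we enlarge $R$ to $R_0$ and count these solutions by the Chinese remainder theorem.

Write $\nu=\#\Omega_p(q)$ and $\nu'=\#\Omega_p(r)$. If $p\mid u$, then $a\equiv n/v$ is fixed modulo $p$, while $b$ is either equidistributed or unconstrained. The case $p\mid v$ is symmetric. If $p\mid g$ and $p\nmid uv$, then $j$ must avoid $\nu+\nu'-c_p(n)$ classes. So the number of solutions is $g\,\delta(q)\delta(r)\fS(n)$, where in these three cases $\fS_p(n)$ equals
\[
\frac{\mathbf 1[n/v\notin\Omega_p(q)]}{1-\nu/p},\qquad\frac{\mathbf 1[-n/u\notin\Omega_p(r)]}{1-\nu'/p},\qquad\frac{p\,(p-\nu-\nu'+c_p(n))}{(p-\nu)(p-\nu')}.
\]
This proves \eqref{eq:overlap}.

We have $\nu,\nu'\leq\min(2,p-1)$. In the third case, $c_p(n)\leq\min(\nu,\nu')$ and $c_p$ has mean $\nu\nu'/p$. Parts (a) and (b) can now be read off from the formulas. For (c), apply Lemma~\ref{lem:sieve} to each of the intervals $\{\Lambda>h\}$ and integrate over $0<h\leq16/D$.
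\end{proof}

\section{Reductions}\label{sec:reductions}

This section isolates the terms of \eqref{eq:overlap} that can be large. Let $\cS\subseteq[1,\exp\exp L]$ be a set of denominators, and suppose that
\begin{equation}\label{eq:weights}
L^{-3}\leq w(q)\leq L^{-\eps}\frac{\varphi(q)}q\quad(q\in\cS),\qquad M:=\sum_{q\in\cS}\mu(q)\leq2 .
\end{equation}
All pairs are taken from $\cS\times\cS$. To a type $(s,t)$ we attach the parameters
\[
T=\max(L,s,t,1/s,1/t),\qquad Z=(\log T)^6 .
\]

The \emph{forms} of a pair $(q,r)$ are the at most four functions
\[
F(n)=k_1k_2n+\ell_1k_2v-\ell_2k_1u,
\]
where $(k_1,\ell_1)\in\{(1,0),(k_q,\ell_q)\}$ and $(k_2,\ell_2)\in\{(1,0),(k_r,\ell_r)\}$. If $c_p(n)>0$, then $p\mid F(n)$ for some form with $p\nmid k_1k_2$. Call $n$ \emph{degenerate} if some form vanishes at $n$. Each pair has at most four degenerate integers.

\begin{lemma}\label{lem:degenerate}
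Summed over all pairs, the degenerate terms in \eqref{eq:overlap} contribute
\[
\ll L^{-\eps/10}M+\sum_{q\in\cS}\mu(q)\frac{w(q)}{\delta(q)} .
\]
\end{lemma}

\begin{proof}
Let $n=av-bu$ be active, and suppose that $F(n)=0$. Then
\[
\frac{k_1a+\ell_1}{k_1q}=\frac{k_2b+\ell_2}{k_2r}.
\]
Put $e_1=\gcd(k_1a+\ell_1,q)$ and $e_2=\gcd(k_2b+\ell_2,r)$. The two numerators are coprime to $k_1$ and $k_2$ respectively, so comparing reduced denominators gives
\begin{equation}\label{eq:degratio}
\frac uv=\frac{k_2e_1}{k_1e_2},\qquad e_1,e_2\leq z^4 .
\end{equation}

We first show that if $q$ and $r$ are both resonant, then $F$ is not one of the two mixed forms. By symmetry, suppose that $(k_1,\ell_1)=(1,0)$ and $(k_2,\ell_2)=(k_r,\ell_r)$. Then $e_1=1$, so $u\leq k_r\leq\psi^*(r)^{-1/10}$. Also $n=u\ell_r/k_r$. Hence
\[
|\gamma|v-\psi_0^{2/5}\leq|n+\gamma(v-u)|<D\leq4v\psi_0+4\psi_0^{9/10},
\]
which is impossible when $\psi_0$ is small.

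If $q=r$, it follows that $n=0$. Since $\fS(0)=1/\delta(q)$ and $D\geq\psi(q)$, this term contributes $O(\mu(q)w(q)/\delta(q))$.

Now let $q\neq r$. Then $n\neq0$, because the fractions $a/q$ and $b/r$ are reduced. From $F(n)=0$ we get $|n|\ll uv$. Suppose that $p\nmid uv$ and $c_p(n)=2$. Then $q$ and $r$ are both resonant, so $F$ is the form built from $(k_q,\ell_q)$ and $(k_r,\ell_r)$. Thus $(-\ell_q/k_q,-\ell_r/k_r)$ is one of the two pairs counted by $c_p(n)$. The other differs from it in both coordinates, so it is $(0,0)$, and therefore $p\mid n$. Lemma~\ref{lem:overlap}(a,b) now gives
\[
\fS(n)\leq\frac g{\varphi(g)}\prod_{p\mid uvn}\Big(1+\frac6p\Big)\ll\frac g{\varphi(g)}(uv)^{1/4}.
\]
We have $D\geq(uv\,\psi(q)\psi(r))^{1/2}$, and both $w(q)$ and $w(r)$ are at most $L^{-\eps}\varphi(g)/g$. So the term is
\[
\ll L^{-\eps}(\mu(q)\mu(r))^{1/2}(uv)^{-1/4}\leq L^{-\eps}(\mu(q)+\mu(r))(uv)^{-1/4}.
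\]

Fix $q$. By \eqref{eq:degratio}, the number $r$ is determined by $k_1\in\{1,k_q\}$, by $e_1,e_2\leq z^4$, and by $k_2$. Moreover $uv\geq z^{-4}\max(k_1/k_2,k_2/k_1)$. The possible values of $k_2$ are $1$ and denominators of convergents of $\gamma$, and each dyadic interval contains $O(1)$ of them. Hence the sum of $(uv)^{-1/4}$ over the relevant $r$ is $O(z^9)$. The same bound holds with $q$ and $r$ exchanged. Since $L^{-\eps}z^9=L^{-\eps/10}$, the lemma follows.
\end{proof}

Call a pair \emph{exceptional} if $u$ or $v$ is rich, or if there are a form $F$ and an $n$ in the window such that $F(n)$ is nonzero and rich in the set of primes $p\in(Z,e^{2T}]$ with $p\nmid k_1k_2$.

The primes $p>e^{2T}$ dividing $qr$ have reciprocal sum at most $2e^{-T}$, because $\log(qr)\leq2e^T$. So for a pair that is not exceptional, Lemma~\ref{lem:overlap}(a,b) gives
\begin{equation}\label{eq:large}
\prod_{p\mid qr,\ p>Z}\fS_p(n)\leq1+O((\log T)^{-2})\qquad\text{for all nondegenerate $n$ in the window.}
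\end{equation}

\begin{lemma}\label{lem:exceptional}
For every $A>0$, the ratios of the exceptional pairs of a given type form a set of density $\ll_AT^{-A}$.
\end{lemma}

\begin{proof}
By \eqref{eq:rich}, we may disregard the ratios for which $u$ or $v$ is rich. Fix a dyadic box $u\sim U$, $v\sim V$. By symmetry, assume that $U\geq V$. The type and the box determine $\psi^*(q)=s/V$ and $\psi^*(r)=t/U$, and both are at least $1/(TU)$. They therefore determine $(k_q,\ell_q)$ and $(k_r,\ell_r)$, and we may fix one of the forms $F$. Put $H=\exp((\log T)^2)$, and note that $D\leq8T$.

Suppose first that there are no coprime $k_0,\ell_0$ with
\begin{equation}\label{eq:k0}
1\leq k_0\leq H,\qquad|k_0\gamma-\ell_0|\leq H/U .
\end{equation}
Then $U>H$, as otherwise $k_0=1$ would qualify. Fix $v$, and list the values of $F$ at the points $(u,n)$ with $u\sim U$ and $n$ in the window. If $\gcd(d,k_1k_2)=1$, the condition $d\mid F$ defines a coset of a lattice of index $d$. By Lemma~\ref{lem:lattice}, it holds for $\ll TU/d+TU/H$ of the points. Lemma~\ref{lem:rich} with $J=\lceil\log T\rceil$ bounds the number of values of $u$ that occur by $O_A(UT^{-A})$, as required.

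Suppose instead that \eqref{eq:k0} has a solution. We claim that $k_q,k_r\leq H$. For $k_q$ this is clear unless $q$ is resonant and $\ell_q/k_q\neq\ell_0/k_0$. In that case
\[
1\leq|k_q\ell_0-k_0\ell_q|\leq k_q\big(H/U+H\psi^*(q)^{1/2}\big)\leq2HTk_q\psi^*(q)^{1/2}\leq2HTk_q^{-4},
\]
so again $k_q\leq H$. The same argument applies to $k_r$.

For $n$ in the window, the integer $j=k_0n+\ell_0(v-u)$ satisfies $|j|\leq HD+2H$. Eliminating $n$, we obtain
\[
k_0F(n)=c_0+c_1u+c_2v\qquad\text{with integers }|c_0|,|c_1|,|c_2|\leq H^4 .
\]
It therefore suffices to count, for each of the $O(H^{12})$ triples $(c_0,c_1,c_2)$, the points of the box at which $c_0+c_1u+c_2v$ is nonzero and rich.

If $c_1\neq0$, fix $v$ and apply \eqref{eq:rich} with $X=5H^4U$. If $c_1=0\neq c_2$, fix $u$ and take $X=3H^4V$. If $c_1=c_2=0$ there are no such points, since \eqref{eq:rich} shows that no integer $0<|c_0|\leq H^4$ is rich. In total, the density is $\ll H^{16}\exp(-(\log T)^4)\ll_AT^{-A}$.
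\end{proof}

The last reduction shows that a very short window rarely contains a nondegenerate integer.

\begin{lemma}\label{lem:short}
Let $(s,t)$ be a type with $D$ sufficiently small and $\min(s,t)\geq D^{3/2}$. Consider the pairs of this type whose window contains a nondegenerate integer. Their ratios form a set of density $\ll D^\kappa$.
\end{lemma}

\begin{proof}
Fix a dyadic box, with $U\geq V$ as before. Both $\psi^*(q)$ and $\psi^*(r)$ lie in $[D^{3/2}/U,D]$. Suppose that there are coprime $k_0,\ell_0$ with
\begin{equation}\label{eq:k0short}
1\leq k_0\leq D^{-\kappa},\qquad|k_0\gamma-\ell_0|\leq D^{3/4}/U .
\end{equation}
Then $q$ and $r$ are both resonant, with the same fraction $\ell_0/k_0$. Every $n$ in the window satisfies
\[
|k_0n+\ell_0(v-u)|\leq D^{1-\kappa}+2D^{3/4}<1 .
\]
So the integer on the left is zero, and $n$ is degenerate. Such a box contributes nothing.

Now suppose that \eqref{eq:k0short} has no solution. If $2U\leq D^{-\kappa}$, the box again contributes nothing. Indeed, when $u\neq v$, an integer $n$ in the window would give the solution $\ell_0/k_0=n/(u-v)$. When $u=v$, the window contains only $n=0$, which is degenerate.

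Finally, if $2U>D^{-\kappa}$, apply Lemma~\ref{lem:lattice} with $d=1$. For each $v$, the number of $u\sim U$ with a nonempty window is $\ll UD+1+UD^\kappa+UD^{1/4}\ll UD^\kappa$.
\end{proof}

\section{The second moment}

\begin{proposition}\label{prop:moment}
Under the assumptions \eqref{eq:weights},
\[
\int\Big(\sum_{q\in\cS}f_q\Big)^2\leq4M^2+O\Big(\frac M{(\log L)^2}+\sum_{q\in\cS}\mu(q)\frac{w(q)}{\delta(q)}\Big).
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:degenerate}, it suffices to sum the nondegenerate terms of \eqref{eq:overlap}. Define the \emph{mass} of a set of pairs to be the sum of $\mu(q)\mu(r)$ over it. We have two bounds for masses.

First, apply Theorem~\ref{thm:HVW} to $x=L^\eps\mu/(4s)$ and $y=L^\eps\mu/(4t)$, restricted to $\cS$. It shows that the pairs of type $(s,t)$ have mass
\begin{equation}\label{eq:dense}
\ll_\sigma(st\,L^{-2\eps})^\sigma M .
\end{equation}
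Second, apply Theorem~\ref{thm:sparse} to $x=\psi/s$ and $y=\psi/t$, and use $\mu\leq\psi\leq L^3\mu$. It shows that the pairs of type $(s,t)$ with ratio in a set of density at most $\beta$ have mass
\begin{equation}\label{eq:sparse}
\ll_\sigma\beta^{1/10}L^{C(\sigma)}(st)^\sigma M ,
\end{equation}
for some $C(\sigma)\geq1$.

There are $O((\log X)^2)$ types with $T\leq X$, and $T\geq L$ always. It follows that contributions of size $O(T^{-c}M)$ per type, with $c>0$ fixed, add up to $O(L^{-c/2}M)$. We call such contributions \emph{negligible}.

\paragraph{Exceptional pairs.}
A window contains at most $2D+1$ integers, and $\fS\leq\prod_{p\mid qr}(1+6/p)\ll L^6$. So the sum over $n$ in \eqref{eq:overlap} is $\ll(1+1/D)L^6\ll T^7$. By \eqref{eq:sparse} with $\sigma=2/5$, and Lemma~\ref{lem:exceptional} with $A$ large, the exceptional pairs are negligible. All pairs below are nonexceptional.

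\paragraph{Long windows.}
Suppose that $D\geq T^{\eps/4}$. By \eqref{eq:large} and Lemma~\ref{lem:overlap}(c), the sum over nondegenerate $n$ is at most $4+O((\log L)^{-2})$. Together, these pairs contribute at most $4M^2+O(M(\log L)^{-2})$.

\paragraph{Short windows.}
Suppose that $D<T^{\eps/4}$, and put $m=\min(s,t)$. Then $T=\max(L,1/m)$ and $st\leq mD\leq D^2$. By \eqref{eq:large}, a nondegenerate $n$ has $\fS(n)\ll(\log Z)^6\ll\log T$. So the type contributes $\ll E\log T$, where $E$ is $1+1/D$ times the mass of those pairs whose window contains a nondegenerate integer. We show that $E$ is negligible.

Put $\sigma_0=1/2-\kappa/40$ and $B=40C(\sigma_0)/\kappa$. There are four cases.
\begin{enumerate}
\item $D\geq1$. If $T=L$ then $st\leq L^{\eps/2}$, and if $T=1/m$ then $st\leq T^{-1/2}$. In both cases $st\,L^{-2\eps}\leq T^{-\eps}$. So \eqref{eq:dense} with $\sigma=2/5$ gives $E\ll T^{-2\eps/5}M$.

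\item $D<1$ and $m<D^{3/2}$. With $\sigma=9/20$, the bound \eqref{eq:dense} gives
\[
E\ll D^{-11/20}m^{9/20}L^{-9\eps/10}M\leq m^{1/12}L^{-9\eps/10}M .
\]
This is negligible, since $T=\max(L,1/m)$ and $m<1$.

\item $L^{-B}\leq D<1$ and $m\geq D^{3/2}$. Here $T\leq L^{2B}$. If $\sigma$ is close enough to $1/2$ in terms of $B$ and $\eps$, then \eqref{eq:dense} gives
\[
E\ll D^{2\sigma-1}L^{-2\eps\sigma}M\leq L^{B(1-2\sigma)-2\eps\sigma}M\leq L^{-\eps/2}M .
\]

\item $D<L^{-B}$ and $m\geq D^{3/2}$. Here $T\leq D^{-3/2}$. Lemma~\ref{lem:short} and \eqref{eq:sparse} with $\sigma=\sigma_0$ give
\[
E\ll D^{\kappa/10+2\sigma_0-1}L^{C(\sigma_0)}M=D^{\kappa/20}L^{C(\sigma_0)}M\leq D^{\kappa/40}M .
\]
\end{enumerate}
Each of these bounds is negligible, and remains so after multiplication by $\log T$.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:dioph}(a)}

For $\gamma=0$, Theorem~\ref{thm:main} is contained in \cite{KM}, so let $\gamma\neq0$. For Theorem~\ref{thm:main}, take $\eps=1/2$ and $\Delta(q)=\log\log q/\log\log\log q$. For Theorem~\ref{thm:dioph}(a), we may assume that $\eps\leq1/2$, and we take $\Delta(q)=(\log\log q)^\eps$. In both cases put
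\[
w(q)=\frac{\varphi(q)}{2q\,\Delta(q)},
\]
so that $\sum\mu(q)$ diverges.

Divide the large integers into \emph{blocks} $\{q:L/2<\log\log q\leq L\}$ with $L$ dyadic. Define $f_q$ using the value of $L$ that belongs to the block of $q$. The bounds on $w$ in \eqref{eq:weights} then hold for large $q$. We also have
\begin{equation}\label{eq:height}
w(q)\ll\delta(q).
\end{equation}
For Theorem~\ref{thm:dioph}(a), this is because $\delta(q)=\varphi(q)/q$. For Theorem~\ref{thm:main}, it follows from Mertens' theorem:
\[
\delta(q)\geq\frac{\varphi(q)}q\prod_{p\mid q,\ p>z}\Big(1-\frac1{p-1}\Big)\gg\frac{\varphi(q)}q\cdot\frac{\log z}{\log\log q}\gg\frac{\varphi(q)}q\cdot\frac{\log\log\log q}{\log\log q}.
\]
This is the step that dictates the extra factor in Theorem~\ref{thm:main}.

We now shrink $\psi$ in three ways, none of which destroys divergence. We replace $\psi$ by $\min(\psi,1/w)$. We discard every $q$ with $\psi(q)<q^{-2}$. Finally, we keep either only the blocks with $\log_2L$ even, or only those with $\log_2L$ odd.

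Since $\mu\leq1$, there are finite sets $\cS$ of remaining denominators, with $\min\cS$ arbitrarily large, such that $1\leq\sum_{q\in\cS}\mu(q)\leq2$. Put $f=\sum_{q\in\cS}f_q$. We claim that
\begin{equation}\label{eq:L2}
\int f^2\ll1 .
\end{equation}
By Proposition~\ref{prop:moment} and \eqref{eq:height}, the pairs within one block contribute at most a constant times the sum of $\mu$ over the part of $\cS$ in that block. These contributions add up to $O(1)$.

Now let $q<r$ lie in different blocks. Then $\log r>(\log q)^2$, and so
\[
D\geq v\psi(q)\geq r/q^3\geq r^{1/2}.
\]
Apply Lemma~\ref{lem:overlap}(c) with $T=r$. The primes $p>(\log r)^6$ dividing $qr$ contribute a bounded factor to $\fS$, so $\int f_qf_r\ll\mu(q)\mu(r)$. This proves \eqref{eq:L2}.

The error term in Lemma~\ref{lem:numerators} is $O(q^{1/2})$, while $\delta(q)\gg L^{-3}$ and $\psi(q)\leq L^3$. So for every fixed interval $I\subseteq\TT$ we have $\int_If_q=(\Leb(I)+o(1))\int f_q$ as $q\to\infty$. Since $\int f\geq1$, it follows that
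\begin{equation}\label{eq:local}
\int_{G}f\geq\Leb(G)-o(1)\qquad(\min\cS\to\infty)
\end{equation}
for every fixed finite union of intervals $G$.

Fix $q_0$, and let $G_0$ be the complement of $\bigcup_{q\geq q_0}A_q$. Once $\min\cS\geq q_0$, the function $f$ vanishes on $G_0$. By \eqref{eq:L2}, \eqref{eq:local} and Cauchy--Schwarz, every finite union of intervals $G$ therefore satisfies
\[
\Leb(G)\ll\Leb(G\setminus G_0)^{1/2}.
\]
Letting $G$ approximate $G_0$ in measure, we find that $\Leb(G_0)=0$. As $q_0$ was arbitrary, $\Leb(W'(\psi,\gamma))=1$. \qed

\section{Proof of Theorem~\ref{thm:dioph}(b)}

We may assume that $\eps\leq1/2$. Let $Q$ be large, and put
\[
L=\Psi(Q)^{1/\eps},\qquad w(q)=\frac{\varphi(q)}{q\,\Psi(Q)},\qquad\cS=\{q\leq Q:\psi(q)>0\}.
\]
By hypothesis $Q\leq\exp\exp L$, and \eqref{eq:weights} holds with $M=1/2$. No $q$ is resonant and $\psi\leq1/2$, so $f_q=\mathbf 1_{A_q}/\Psi(Q)$.

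Write $N(x,Q)=\#\{q\leq Q:x\in A_q\}$. The function $N(\cdot,Q)/\Psi(Q)$ has mean $1$, so Proposition~\ref{prop:moment} gives
\[
\int\left(\frac{N(x,Q)}{\Psi(Q)}-1\right)^2dx\ll\frac1{(\log\Psi(Q))^2}.
\]
Fix $\eta>0$, and let $Q_j$ be the least integer with $\Psi(Q_j)\geq(1+\eta)^j$. Along this sequence the right-hand side is summable. Hence $N(x,Q_j)/\Psi(Q_j)\to1$ for almost every $x$.

The increments of $\Psi$ are at most $1$, so $\Psi(Q_{j+1})/\Psi(Q_j)\to1+\eta$. By monotonicity, for almost every $x$, all limit points of $N(x,Q)/\Psi(Q)$ lie in $[(1+\eta)^{-1},1+\eta]$. Letting $\eta\to0$ along a sequence completes the proof. \qed

\begin{thebibliography}{99}

\bibitem{ABH} C.~Aistleitner, B.~Borda and M.~Hauke, On the metric theory of approximations by reduced fractions: a quantitative Koukoulopoulos--Maynard theorem, \emph{Compos. Math.} 159 (2023), 207--231.

\bibitem{ALMTZ} C.~Aistleitner, T.~Lachmann, M.~Munsch, N.~Technau and A.~Zafeiropoulos, The Duffin--Schaeffer conjecture with extra divergence, \emph{Adv. Math.} 356 (2019).

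\bibitem{BHV} V.~Beresnevich, M.~Hauke and S.~Velani, Borel--Cantelli, zero-one laws and inhomogeneous Duffin--Schaeffer, preprint, 2024.

\bibitem{CT} S.~Chow and N.~Technau, Littlewood and Duffin--Schaeffer-type problems in Diophantine approximation, \emph{Mem. Amer. Math. Soc.} 296 (2024).

\bibitem{DS} R.~J. Duffin and A.~C. Schaeffer, Khintchine's problem in metric Diophantine approximation, \emph{Duke Math. J.} 8 (1941), 243--255.

\bibitem{GW} B.~Green and A.~Walker, Extremal problems for GCDs, \emph{Combin. Probab. Comput.} 30 (2021), 922--929.

\bibitem{HMP} M.~Hauke-Treuer, J.~Maynard and A.~Pollington, Counterexamples to the inhomogeneous Duffin--Schaeffer conjecture, arXiv:2609.30921.

\bibitem{HVW} M.~Hauke-Treuer, S.~Vazquez and A.~Walker, Proving the Duffin--Schaeffer conjecture without GCD graphs, \emph{Trans. Amer. Math. Soc.}, to appear; arXiv:2404.15123.

\bibitem{HPV} A.~Haynes, A.~Pollington and S.~Velani, The Duffin--Schaeffer conjecture with extra divergence, \emph{Math. Ann.} 353 (2012), 259--273.

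\bibitem{HL} Y.~He and L.~Liao, Counterexamples to the inhomogeneous Duffin--Schaeffer conjecture for a residual set of shifts, arXiv:2609.30870.

\bibitem{KM} D.~Koukoulopoulos and J.~Maynard, On the Duffin--Schaeffer conjecture, \emph{Ann. of Math. (2)} 192 (2020), 251--307.

\bibitem{OAI} OpenAI, The weak inhomogeneous Duffin--Schaeffer conjecture, preprint, 25 September 2026, \texttt{github.com/openai/math}.

\bibitem{PV} A.~D. Pollington and R.~C. Vaughan, The $k$-dimensional Duffin and Schaeffer conjecture, \emph{Mathematika} 37 (1990), 190--200.

\bibitem{R17} F.~A. Ram\'irez, Counterexamples, covering systems, and zero-one laws for inhomogeneous approximation, \emph{Int. J. Number Theory} 13 (2017), 633--654.

\bibitem{Rboot} F.~A. Ram\'irez, Metric bootstraps for limsup sets, arXiv preprint, 2024.

\bibitem{Schmidt} W.~M. Schmidt, Metrical theorems on fractional parts of sequences, \emph{Trans. Amer. Math. Soc.} 110 (1964), 493--518.

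\bibitem{Szusz} P.~Sz\"usz, \"Uber die metrische Theorie der Diophantischen Approximation, \emph{Acta Math. Acad. Sci. Hungar.} 9 (1958), 177--193.

\bibitem{Yu19} H.~Yu, A Fourier-analytic approach to inhomogeneous Diophantine approximation, \emph{Acta Arith.} 190 (2019), 263--292.

\bibitem{Yu21} H.~Yu, On the metric theory of inhomogeneous Diophantine approximation: an Erd\H{o}s--Vaaler type result, \emph{J. Number Theory} 224 (2021), 243--273.

\end{thebibliography}

\end{document}
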